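\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Conj}[Theo]{Conjecture}
\newtheorem{Def}[Theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\zp}{\mathbb Z_p}
\newcommand{\T}{\mathbf T}
\newcommand{\HH}{\mathbf H}
\newcommand{\RG}{\mathbf{R\Gamma}}
\newcommand{\z}{\mathbf z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\rhobar}{\bar\rho}
\DeclareMathOperator{\End}{End}
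\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Nm}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frac}{Frac}
\title{The Equivariant Tamagawa Number Conjecture for modular motives over an arbitrary component of the Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We define a fundamental line over each local component of the $p$-adic Hecke algebra and show that Kato's zeta elements, for all newforms of weight at least two, are the specializations of one element of this line. This is one inclusion of the Equivariant Tamagawa Number Conjecture with coefficients in the Hecke algebra. It is proved for every prime $p$ (over $\Q(i)$ when $p=2$) and with no hypothesis on the residual representation. On every Eisenstein component we prove the full conjecture. On the other components, the full conjecture is shown to be equivalent to the main conjecture for any single form.
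\end{abstract}

\section{Introduction}
\subsection{Motivation}
\paragraph{The main conjecture for a modular motive}
Fix a prime $p$ and a finite set of primes $\Sigma\ni p$. Put $F=\Q$ if $p$ is odd and $F=\Q(i)$ if $p=2$. Let $\Gamma$ be the Galois group of the cyclotomic $\zp$-extension of $F$ and let $\Lambda=\zp[[\Gamma]]$. A $p$-adic representation $M$ of $G=G_{\Q,\Sigma}$ has an Iwasawa complex, with cohomology $\HH^i(M)$, and a fundamental line:
\[
\RG(M)=R\Gamma(G_{F,\Sigma},M(1)\hat\otimes\Lambda),\qquad
\Delta(M)=\Det^{-1}\RG(M)\otimes\Det^{-1}(M^+\hat\otimes\Lambda).
\]
Here $M^+=H^0(F\otimes\R,M)$.

Let $f$ be a newform of weight $k\geq2$ unramified outside $\Sigma$, and let $U$ be a stable $\cO$-lattice in its Galois representation $V(f)$. Kato \cite{Ka} constructed a zeta morphism $z_f:V(f)^+\otimes\Lambda\to\HH^1(V(f))$ which encodes the values $L_\Sigma(f,\chi,r)$ for $1\leq r\leq k-1$. It defines an element $\z(f)$ of $\Delta(U)\otimes\Frac\Lambda$. The \emph{main conjecture for $f$} says that $\z(f)$ is a basis of $\Delta(U)$, that is,
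\begin{equation}\label{EqMC}
\ch\HH^2(U)=\ch\big(\HH^1(U)/z_f(U^+\otimes\Lambda)\big).
\end{equation}
The right-hand side is read as a fractional ideal if $z_f$ has denominators. For odd $p$, this statement for $f$ and its Teichm\"uller twists is \cite[Conjecture 12.10]{Ka}.

\paragraph{Coefficients in the Hecke algebra}
Let $\rhobar$ be the semisimple residual representation of some such form. Let $\cF$ be the set of all newforms of weight at least $2$, unramified outside $\Sigma$, whose residual representation is a Galois conjugate of $\rhobar$. Let $\T$ be the local $p$-adic Hecke algebra acting on $\cF$. In Section \ref{SubLine} we define a free $\T[[\Gamma]]$-module $\Delta_\T$ of rank one which specializes to $\Delta(U)$ at each $f\in\cF$. If $\rhobar$ is irreducible, it is the fundamental line of the representation $G\to\mathrm{GL}_2(\T)$, normalized as in \cite{FoW}. The Equivariant Tamagawa Number Conjecture (ETNC) with coefficients in $\T$ has two parts.

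\begin{Conj}\label{ConjETNC}
\begin{enumerate}
\item There is an element $\z_\T\in\Delta_\T$ which specializes to $\z(f)$ for all $f\in\cF$.
\item This element is a basis of $\Delta_\T$.
\end{enumerate}
\end{Conj}

Both parts pass by base change to the Hecke algebras of fixed weight and level, and to Hida's ordinary algebras. The first is the inclusion asserted by the main theorem of Fouquet \cite[Theorem 1.1]{Fo1}. That theorem concerns a fixed weight, and it assumes that $p$ is odd and that:
\begin{enumerate}
\item $\rhobar$ is absolutely irreducible over the quadratic subfield of $\Q(\mu_p)$;
\item $\rhobar|_{G_{\Q_p}}$ is flat up to twist, or is reducible and not scalar;
\item $\rhobar(G_{\Q_\ell})$ contains a non-trivial unipotent element for some $\ell\,\|\,N(\rhobar)$.
\end{enumerate}

Nakamura \cite{Na} and Colmez--Wang \cite{CW} later constructed zeta morphisms over $\T$ using the $p$-adic Langlands correspondence, for irreducible $\rhobar$ subject to conditions at $p$. Fouquet--Wan \cite{FoW} and Fouquet \cite{Fo2} deduced cases of the universal conjecture. They keep conditions at $p$, and assume either a ramified Steinberg prime or an image containing $\mathrm{SL}_2(\FF_p)$. For a single residually irreducible lattice and odd $p$, Xu \cite{Xu} has recently removed the hypothesis on the image, following work of OpenAI \cite{OA} and of Fan and Wan. For reducible $\rhobar$ there are results on individual ordinary forms, such as \cite{GV,CGS}. In that case $\T$ need not carry a free Galois representation.

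\subsection{Main results}
We remove every hypothesis from the first part of the conjecture.

\begin{Theo}\label{TheoMain}
For every prime $p$, every $\Sigma$ and every $\rhobar$, irreducible or not, there is a unique $\z_\T\in\Delta_\T$ which specializes to $\z(f)$ for all $f\in\cF$.
\end{Theo}

On Eisenstein components we obtain the whole conjecture.

\begin{Theo}\label{TheoEis}
If $\rhobar$ is reducible over $\bar\FF_p$, then $\z_\T$ is a basis of $\Delta_\T$.
\end{Theo}

No condition is imposed on the two characters of $\rhobar$ or on the ring $\T$. For instance, if $p\leq7$ and $\Sigma=\{p\}$, every component is Eisenstein, so the ETNC holds over the entire Hecke algebra of $p$-power level.

\begin{Cor}\label{CorDiv}
For every newform of weight at least $2$, every prime $p$ and every stable lattice, the left-hand side of \eqref{EqMC} divides the right-hand side. Equality holds if the form is residually reducible.
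\end{Cor}

\begin{Cor}\label{CorProp}
For every $p$ and $\rhobar$, the following assertions are equivalent.
\begin{enumerate}
\item Conjecture \ref{ConjETNC} holds for $\T$.
\item The main conjecture holds for all $f\in\cF$.
\item The main conjecture holds for one $f\in\cF$.
\end{enumerate}
\end{Cor}

Thus each known case of \eqref{EqMC}, for example those in \cite{SU,CLW,Xu}, gives the ETNC on the whole component containing it.

\subsection{Outline of the proofs}
\paragraph{Saturation of the Hecke algebra}
Kato's construction gives a zeta morphism on the homology $H$ of a modular curve. We view it as a class with coefficients in an order $A\subset\End(H)$. By Poincar\'e duality, reduced norms of elements of $A$ are rational Hecke operators preserving $H$. At a fixed level such operators need not be integral, but we show that they become so when they come from a level sufficiently divisible by $p$ (Proposition \ref{PropSat}). This replaces multiplicity one, Taylor--Wiles systems and the $p$-adic Langlands correspondence. Comparing N\'eron differentials with $q$-expansions is a familiar device, see \cite{ARS,CNS}; here it is combined with the ramification of the tower at the cusps.

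\paragraph{Tame extensions}
Kato's theorem handles the height one primes of $\Lambda$ other than $(p)$. At $(p)$, the module $\HH^2$ vanishes if $\rhobar$ is reducible. If $\rhobar$ is irreducible, we make it vanish by deforming along tamely ramified characters. The use of such deformations, and the computation of their Bockstein maps through cochains and commutators, are due to \cite{OA}, to Fan and Wan, and to Xu (see \cite[\S\S1.5, 1.7]{Xu}). We need a two-variable form that works over a non-commutative order and at $p=2$, and we prove it in full.

\paragraph{The Eisenstein case}
Residues of Beilinson--Kato elements at the cusps are products of a Stickelberger element and a cyclotomic unit. Computations at the cusps of this kind, like zeta morphisms on the whole of $H$, go back to Fukaya--Kato \cite{FK2}. The cuspidal class group allows us to read $\z_\T$ modulo the maximal ideal from these residues. The classical main conjecture then gives Theorem \ref{TheoEis}.

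\paragraph{What is not proved}
We do not prove the second part of Conjecture \ref{ConjETNC} for a general irreducible $\rhobar$; Corollary \ref{CorProp} only reduces it to one form. For $p=2$ our statements concern the base field $\Q(i)$, not $\Q$.

\section{Notations}
\paragraph{General notations}
Let $\iota$ be complex conjugation, $\epsilon$ the cyclotomic character and $\nu=[F:\Q]$. Put $e=(1+\iota)/2$ if $p$ is odd and $e=1$ if $p=2$, so that $M^+=eM$. Frobenius elements are arithmetic, and $\sigma_a$ raises roots of unity to the power $a$. ``Irreducible'' means absolutely irreducible. The ring $\cO$ is the ring of integers of a large enough finite extension of $\Q_p$, and $\Lambda_\cO=\cO[[\Gamma]]$.

We identify $\Gamma$ with the Galois group of the $\zp$-extension $\Q_\infty/\Q$, and $\Lambda$ with $\zp[[t]]$. The group $G$ acts on $\Lambda$ by the inverse $\kappa$ of the tautological character. A subscript $(p)$ denotes localization at the prime $p\Lambda$. A subscript $m$, as in $\HH^i_m$, means that the prime divisors of $m$ are added to $\Sigma$. On finitely generated $\zp$-modules $\HH^0$ vanishes. Hence $\HH^1$ is left exact, and $\HH^1(M)$ has no $p$-torsion if $M$ has none.

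\subsection{Hecke algebras and Galois representations}
We normalize $V(f)$ so that $\Fr_\ell$ has trace $a_\ell(f)$ and determinant $\varepsilon_f(\ell)\ell^{k-1}$. The ring $\T$ is the closed $\zp$-subalgebra of $\prod_{f\in\cF}\bar\Z_p$ generated by the families $T_\ell$ and $S_\ell$ of these numbers, for $\ell\notin\Sigma$. It is local, with maximal ideal $\m$ and residue field $\FF$. The projection at $f$ is $\lambda_f$. The trace and determinant on $G$ take values in $\T$.

A \emph{level} is an integer $N\geq5$, divisible by $p^2$, whose set of prime divisors is $\Sigma$. Let $\cF_N\subset\cF$ consist of the forms of weight $2$ and conductor dividing $N$, and let $\T_N$ be the corresponding quotient of $\T$.

Fix an element $\gamma_p$ of the inertia group of $F$ above $p$ which generates $\Gamma$, and put
\[
D=1-\tr(\gamma_p)\kappa(\gamma_p)+\det(\gamma_p)\kappa(\gamma_p)^2\in\T[[\Gamma]].
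\]
This element is non-zero modulo $\m$. Write $D_f=\lambda_f(D)$.

\subsection{Modular curves and their cohomology}
The curve $Y_1(N)$ classifies elliptic curves $E$ with a point of order $N$. Put
\[
\cH_{N,k}=H^1(Y_1(N)_{\bar\Q},\mathrm{Sym}^{k-2}T_pE)(1),\qquad\cH_N=\cH_{N,2},
\]
with the covariant Hecke action. Let $H_N$ be the $\m$-part of $H^1(X_1(N)_{\bar\Q},\zp(1))=H_1(X_1(N)(\mathbb C),\zp)$.

The set $\cC_N$ of geometric cusps consists of the points $q^x\zeta$ of order $N$ on the Tate curve, up to sign and monodromy. The width of a cusp is the order of $x$ in $\Q/\Z$. The group $\cT_N=((\Z/N)^\times)^2/\{\pm1\}$ acts on $\cC_N$ by $[a,b]:q^x\zeta\mapsto q^{ax}\zeta^b$. It acts in the same way on the cusps of $X(N)$, commuting with $\mathrm{GL}_2(\Z/N)$. On $\zp[\cC_N]$ we have
\begin{equation}\label{EqCusps}
\sigma_b=[1,b],\qquad\langle a\rangle=[a,a],\qquad T_\ell=[1,\ell]+\ell[\ell,1],\qquad S_\ell=\ell[\ell,\ell].
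\end{equation}
The sequence
\[
0\to H^1(X_1(N)_{\bar\Q},\zp(1))\to\cH_N\xrightarrow{\ \partial\ }\zp[\cC_N]^{\deg=0}\to0
\]
has a unique Hecke-equivariant splitting after inverting $p$. Let $\mathrm{Eis}_N\subset\cH_N$ be the kernel of the cuspidal projection, and let $\pr:\cH_N\to H_N[1/p]$ be the $\m$-part of that projection.

Let $B_N$ be the image of $\Q_p[G]$ in $\End(H_N[1/p])$. Then $B_N\otimes\bar\Q_p=\prod_{f\in\cF_N}\End(V(f)\otimes\bar\Q_p)$, so $B_N$ has a trace and a determinant with values in its centre $\T_N[1/p]$. Let $A_N\subset B_N$ be the image of $\T[G]$.

\begin{Def}
An order $A$ of $B_N$ is \emph{admissible} if $A\supset A_N$ and $\det(A)\subset\T_N$.
\end{Def}

In that case $\tr(A)\subset\T_N$ as well, since $\tr x=\det(1+x)-1-\det x$.

\section{The ETNC for modular motives}
\subsection{Review of Kato's Euler system}
Our $V(f)$ is $V_{F_\lambda}(f^*)(k-1)$ in the notation of \cite{Ka}. The morphism $z_f$ is that of \cite[Theorem 12.5(1)]{Ka} for $f^*$, twisted accordingly and multiplied by the Euler factors at the primes of $\Sigma-\{p\}$. We write $z_f(v)$ for $z_f(ev)$. Let $I_f$ be the quotient of the right-hand side of \eqref{EqMC} by the left-hand side.

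\begin{Theo}[{\cite[Theorems 12.4, 12.5]{Ka}}]\label{TheoKato}
The module $\HH^2(V(f))$ is torsion, $\HH^1(V(f))$ is free of rank $\nu$ over $\Lambda_\cO[1/p]$, and $z_f$ is injective on $V(f)^+\otimes\Lambda$. Moreover $D_fI_f\subset\Lambda_\cO[1/p]$, and $I_f\subset\Lambda_\cO[1/p]$ if $k>2$.
\end{Theo}

Indeed, passing from $\Z[1/p]$ to $\Z[1/\Sigma]$ multiplies both sides of \eqref{EqMC} by the same Euler factors. The error term in \cite[Theorem 12.5(3)]{Ka} is the local $\HH^2$ at $p$. It vanishes if $k>2$, and by local duality it is a quotient of $(V(f)\otimes\Lambda)/(1-\gamma_p)$, whose characteristic ideal is $(D_f)$.

We also need the elements from which $z_f$ is built. Let $N$ be a level and $c>1$ an integer prime to $6$ with $c\equiv1\pmod N$. Let $m$ be a product of distinct primes $\ell\equiv1\pmod{2p}$ not dividing $cN$, and put $G_m=(\Z/m)^\times/\{\pm1\}$. Let $(e_1,e_2)$ be the universal basis on $Y(L)$, where $L$ is highly divisible and has the same prime factors as $Nm$. For $\xi\in\mathrm{SL}_2(\Z)$ and $1\leq j\leq k-1$, Kato defines in \cite[5.5, 8.4, 8.9]{Ka} classes
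\[
\delta_{j,\xi}\in\cH_{N,k},\qquad z_{j,\xi,m}\in\HH^1_m(\cH_{N,k}\otimes\zp[G_m]).
\]
They arise from the path $(0,i\infty)$ and from the symbol $\{{}_cg_{e_1},{}_cg_{e_2}\}$ of Siegel units by the same three operations: multiplication by $e_1^{j-1}e_2^{k-1-j}$, translation by $\xi$, and push-forward. We omit $j$ if $k=2$ and $m$ if $m=1$. By Manin's theorem the $\delta_\xi$ generate $\cH_N$. Put
\[
\mu_j=(c^2-c^{1-j}\sigma_c)(c^2-c^{j+1-k}\sigma_c),\qquad\mu=(c^2-\sigma_c)^2 .
\]
For $m=1$ these are units of $\Lambda_{(p)}$.

\begin{Lem}\label{LemKato}
Let $f$ be a newform of weight $k$ unramified outside $\Sigma$ and let $\chi$ be a character of $G_m$. There is a linear map $z_{f,m,\chi}:V(f)^+\to\HH^1_m(V(f)\otimes\chi)$ such that
\[
(\pi\otimes\chi)(z_{j,\xi,m})=\mu_j\,z_{f,m,\chi}(e\pi\delta_{j,\xi})
\]
for all $N,c,j,\xi$ and all $G$-maps $\pi:\cH_{N,k}\to V(f)$. Up to a non-zero constant on each eigenspace of $\iota$, it is the zeta morphism of $f\otimes\chi$ for the set $\Sigma\cup\{\ell\mid m\}$. Moreover
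\[
z_{f,m,1}=\prod_{\ell\mid m}(1-T_\ell\sigma_\ell^{-1}+S_\ell\sigma_\ell^{-2})\cdot z_f .
\]
\end{Lem}

\begin{proof}
This is the argument of \cite[Lemma 13.10]{Ka}. By Atkin--Lehner theory, $\pi$ is a linear combination of degeneracy maps followed by projection to the newform quotient. So it is compatible with the period and comparison maps.

Let $\psi$ be a character of $p$-power conductor, of $\Gamma$ if $p$ is odd. Apply to the left-hand side the dual exponential at $(\psi,k-1)$ and then the period map. By \cite[Theorems 5.6, 9.6]{Ka}, the result is the value of $\mu_j$ times $L_{\Sigma\cup\{\ell\mid m\}}(f,\chi\psi,k-1)\,(\pi\delta_{j,\xi})^\pm$, the sign being determined by $\psi(-1)$.

By \cite[Theorem 12.5(1)]{Ka}, $\mu_j$ times the zeta morphism of $f\otimes\chi$ gives the same values. This is exact if $\chi=1$. In general it holds up to a constant for each sign, which compares the periods of $f$ and $f\otimes\chi$. These $L$-values are non-zero for almost all $\psi$ \cite{JS,Ro}. Since $\HH^1_m$ is torsion-free of rank one for each sign, they determine the class.
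\end{proof}

\subsection{The fundamental line with coefficients in $\T$}\label{SubLine}
Let $\bar G$ be the image of $G$ in $\prod_{f\in\cF}\mathrm{GL}(V(f))$ and let $\cR=\zp[[\bar G]]$. The group $\bar G$ has an open, topologically finitely generated pro-$p$ subgroup. The determinant extends to a quadratic form $\cR\to\T$.

\begin{Lem}\label{LemNrd}
Let $A$ be an admissible order, let $\Omega'$ be a localization of a power series ring over $\zp$, and let $\Phi$ be an endomorphism of a finitely generated projective right $A\otimes\Omega'$-module $P$. There is an element $\Nm\Phi\in\T_N\otimes\Omega'$ with the following property. For every $\T_N$-algebra $R$ and every $\T_N$-algebra map $A\to M_2(R)$ compatible with determinants, $\Nm\Phi$ maps to $\det(\Phi\mid P\otimes_AR^2)$. The same holds with $\cR[[\Gamma]]$ and $\T[[\Gamma]]$ in place of $A\otimes\Omega'$ and $\T_N\otimes\Omega'$.
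\end{Lem}

\begin{proof}
Extend $\Phi$ by the identity to a free module. The matrix $1+Z(\Phi-1)$ is the identity modulo the variable $Z$. So elementary operations over $(A\otimes\Omega')[[Z]]$ make it diagonal. The product of the determinants of the diagonal entries lies in $(\T_N\otimes\Omega')[[Z]]$ and maps to $\det(1+Z(\Phi-1))$ in every representation as above. It is a polynomial, because it is one of bounded degree at every $f$. Evaluate it at $Z=1$.
\end{proof}

The group $G_{F,\Sigma}$ has $p$-cohomological dimension at most $2$. By \cite[Proposition 1.6.5]{FK1}, $\RG(\cR)$ is represented by a complex
\[
P^0\xrightarrow{d^0}P^1\xrightarrow{d^1}P^2
\]
of finitely generated projective right $\cR[[\Gamma]]$-modules, and $P^\bullet\otimes_\cR M$ computes $\RG(M)$. Put $Q=P^0\oplus e\cR[[\Gamma]]$. Tate's Euler characteristic formula shows that $P^1$ and $Q\oplus P^2$ have the same rank against every simple module. As the ring is semilocal, they are isomorphic. Fix an isomorphism $P^1=Q\oplus P^2$. It gives a basis $b(M)$ of $\Delta(M)$ for every representation $M$ of $\bar G$.

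\begin{Def}
The fundamental line $\Delta_\T$ is the $\T[[\Gamma]]$-submodule of $\prod_{f\in\cF}\Delta(V(f))$ generated by $b=(b(V(f)))_f$.
\end{Def}

Two representatives $P^\bullet$ become isomorphic after adding split acyclic complexes. So other choices multiply $b$ by the reduced norm of an automorphism, which is a unit of $\T[[\Gamma]]$ by Lemma \ref{LemNrd}. Thus $\Delta_\T$ is well defined. Likewise $b\mapsto b(M)$ identifies $\Delta_\T\otimes R[[\Gamma]]$ canonically with $\Delta(M)$, for every free representation $M$ of $\bar G$ of rank two over a complete local $\T$-algebra $R$ with the induced trace and determinant. When $\rhobar$ is irreducible this applies to $R=\T$.

Write $\z(f)=\cL_f\,b(V(f))$. Then $\cL_f$ generates $I_f$, and Theorem \ref{TheoMain} says that $(\cL_f)_f\in\T[[\Gamma]]$.

We use the following formula for $\cL_f$. Over a field, consider maps $u:Q\to Q\oplus P^2$ and $d^1:Q\oplus P^2\to P^2$ with $d^1$ surjective and $d^1u=0$. There is a unique scalar $\cL$, the \emph{coordinate} of $(u,d^1)$, such that
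\begin{equation}\label{EqCoord}
\det(s\circ u)=\cL\cdot\det(s,d^1)\qquad\text{for all linear }s:Q\oplus P^2\to Q .
\end{equation}
Indeed both determinants are constant multiples of $\det(s|_{\ker d^1})$, the second with a non-zero constant. If $z$ is a cocycle lifting $z_f$, then $\cL_f$ is the coordinate of $((d^0,z),d^1)$. This coordinate depends only on the cohomology class of $z$ and is homogeneous of degree $\nu$ in $z$.

\begin{Lem}\label{LemInt}
Let $A$ be admissible and let $\Omega'$ be as in Lemma \ref{LemNrd} and local. Let $u$ and $d^1$ be maps as above between finitely generated projective $A\otimes\Omega'$-modules, with $d^1$ surjective. Then the coordinates at the forms $f\in\cF_N$ make up an element of $\T_N\otimes\Omega'$.
\end{Lem}

\begin{proof}
We have $\ker d^1\oplus P^2\simeq Q\oplus P^2$. By cancellation over the semilocal ring $A\otimes\Omega'$, we get $\ker d^1\simeq Q$. So there is an $s$ for which $(s,d^1)$ is an automorphism, and the family of coordinates is $\Nm(s\circ u)\Nm(s,d^1)^{-1}$.
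\end{proof}

Adding a prime $\ell$ to $\Sigma$ extends $P^\bullet$ by the complex given by $1-\Fr_\ell$ on $\cR[[\Gamma]]^\nu$ in degrees $1$ and $2$. Its reduced norm is the Euler factor by which $\det z_f$ is multiplied. So the family $(\cL_f)_{f\in\cF}$ changes only by a unit of $\T[[\Gamma]]$, and both theorems for $\Sigma\cup\{\ell\}$ imply them for $\Sigma$. \emph{From now on we assume $\Sigma\neq\{p\}$.}

\section{Proofs of the main results}
\subsection{Saturation of the Hecke algebra}
\begin{Prop}\label{PropSat}
Every level $N$ divides a level $M$ with the following property. If $h\in\T_M[1/p]$ preserves $H_M$, then the image of $h$ in $\T_N[1/p]$ lies in $\T_N$.
\end{Prop}

\begin{proof}
Let $\phi$ run over a basis of $\Hom(\T_N,\zp)$ and put
\[
g=g_\phi=\sum_{(n,N)=1}\phi(T_n)q^n\in\zp[[q]].
\]
This is a linear combination of $\Sigma$-depleted newforms, hence a cusp form of weight $2$ and level $N_1=N^3$. We have $a_1(hg)=\phi(h)$. So it suffices to show that $hg\in\zp[[q]]$ when $M=N_1p^r$ with $r$ large.

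Let $X$ be the model of $X_1(M)$ over $\Q_p$ which classifies embeddings $\mu_M\hookrightarrow E$. The cusp $\infty$ is rational on $X$. Let $\mathcal X$ be the normalization in $X$ of the $j$-line $\mathbb P^1_{\zp}$. Dividing $E$ by $\mu_M$ identifies $X$ with the usual model. The modular polynomial is monic in both variables, so the two $j$-invariants give the same normalization. Thus $\mathcal X$ is the Katz--Mazur model. It is regular, because the prime-to-$p$ part of $M$ is at least $5$ (\cite[Theorem 5.5.1]{KM}, \cite[Theorem 1.2.1]{Co}).

Let $J$ be the Jacobian of $X$ and $\omega$ the dualizing sheaf of $\mathcal X$. By Raynaud's theorem \cite[9.5/4]{BLR} and duality, $H^0(\mathcal X,\omega)$ is the lattice of N\'eron differentials of $J$. The element $h$ of $\End(J)\otimes\Q_p$ preserves the Tate module, so it lies in $\End(J)\otimes\zp$ and preserves this lattice. The section $\infty$ lies in the smooth locus, so sections of $\omega$ have integral $q$-expansion. It therefore remains to show that $\eta=g\,dq/q$ is a section of $\omega$.

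We have $\omega=\mathcal Hom_{\mathbb P^1}(\cO_{\mathcal X},\Omega^1_{\mathbb P^1})$, and $\eta$ is regular on $X$. So we must check that $\mathrm{Tr}_{X/\mathbb P^1}(y\eta)$ has integral $q$-expansion for every function $y$ integral over $\zp[1/j]$. This expansion is a sum over the geometric cusps of $X$. A cusp of width $w$ contributes the trace, from series in $q^{1/w}$ to series in $q$, of the expansion of $yg$ at that cusp. The expansion of $y$ is integral, and the trace of an integral series is divisible by $w$. So it suffices that $wg$ has integral expansion at each cusp.

If $p^r\nmid w$, the $p$-part of $\mu_{N_1}=p^r\mu_M$ maps into the multiplicative part of the Tate curve. The expansion of $g$ is then integral by the $q$-expansion principle on the moduli scheme of embeddings $\mu_{N_1}\hookrightarrow E$, which is smooth over $\zp$ with geometrically irreducible fibres.

If $p^r\mid w$, we use that $g$ has level $N_1$. It has only finitely many expansions, each with bounded denominators, and we choose $r$ so that $p^r$ clears them.
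\end{proof}

\subsection{Residues at the cusps}
For $L=Np^n$ put $\zeta_L=e^{2\pi i/L}$, and let $a$ and $b$ run over the integers in $[1,L]$ prime to $L$. Let $\mathrm B_2$ be the second Bernoulli polynomial. Define
\[
\theta=\varprojlim_n{\sum_a}'\,\tfrac L2\mathrm B_2(\tfrac aL)\,[a,1]\sigma_a^{-1},\qquad
\mathbf u=\varprojlim_n\sum_b(1-\zeta_L^b)\otimes[1,b]\sigma_b^{-1}.
\]
Here $\sum'$ is half the sum if $p$ is odd, and the sum over $a\equiv1\pmod4$ if $p=2$. The Stickelberger element $\theta$ becomes integral after multiplication by $c^2-\sigma_c$, so it lies in $\zp[\cT_N]\otimes\Lambda_{(p)}$. By Kummer theory and Shapiro's lemma, $\mathbf u\in\HH^1(\zp[\cT_N])$, where $G$ acts as in \eqref{EqCusps}. Put $\Theta=\theta\mathbf u$. For an element $y$ of a finitely generated $\zp[\cT_N]$-module $M$, we obtain $\Theta y\in\HH^1(M)_{(p)}$, naturally in $(M,y)$.

\begin{Lem}\label{LemRes}
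We have $\partial z_\xi=\pm\mu\,\Theta\,\partial\delta_\xi$, with a sign independent of $\xi$.
\end{Lem}

\begin{proof}
On symbols, $\partial$ is the tame symbol up to a fixed sign. We compute on $X(L)$, modulo torsion. By the product formula \cite[1.9]{Ka}, the Siegel unit at the point $q^{a/L}\zeta_L^b$, with $0\leq a<L$, has order $\frac L2\mathrm B_2(\frac aL)$ in $q^{1/L}$. Its leading coefficient is $1-\zeta_L^b$ if $a=0$, and a root of unity otherwise.

The tame symbol of $\{g_{e_1},g_{e_2}\}$ is therefore supported at the cusps where $e_2$ or $e_1$ lies in $\mu_L$. These form the free $\cT_L$-orbits of the two ends of the path,
\[
y_\infty=(q^{1/L},\zeta_L),\qquad y_0=(\zeta_L,q^{-1/L}).
\]
By antisymmetry of the symbol and the identity $\mathrm B_2(1-x)=\mathrm B_2(x)$, the tame symbol is
\[
\pm\sum_{[a,b]\in\cT_L}\tfrac L2\mathrm B_2(\tfrac aL)\,(1-\zeta_L^b)\otimes[a,b](y_\infty-y_0).
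\]
Replacing $g_v$ by ${}_cg_v=g_v^{c^2}/g_{cv}$ multiplies this by $(c^2-[c,1]^{-1})(c^2-[1,c]^{-1})$.

Now translate by $\xi$ and push forward to $X_1(N)\otimes\Q(\mu_{p^n})$. Both operations commute with $\cT_L$, and $[a,b]$ raises the Weil pairing to the power $ab$. This gives the formula at each finite layer, up to roots of unity. The inverse limit of these groups of roots of unity is finitely generated over $\zp$, so it vanishes after localization at $(p)$.
\end{proof}

\subsection{Zeta classes with coefficients in an admissible order}
Every $B_N\otimes\bar\Q_p$-module is a sum of representations $V(f)$. So the maps $z_{f,m,\chi}$ of Lemma \ref{LemKato} assemble to a natural transformation $z_m:V\to\HH^1_m(V\otimes\zp[G_m])$ on such modules. Put $\zeta_m=z_m(1)$ for the module $B_N\otimes\bar\Q_p$ itself. By naturality, $z_m(v)=\zeta_m\cdot v$ for every $v$, and $\zeta_m$ is compatible with change of level. Lemma \ref{LemKato} gives
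\begin{equation}\label{EqPr}
\mu\,z_m(\pr\delta_\xi)=\pr z_{\xi,m}.
\end{equation}

Suppose that $v=\sum n_\xi\delta_\xi$ lies in $H_N$. By Lemma \ref{LemRes}, $\sum n_\xi z_\xi$ has no residue, so it comes from the homology of $X_1(N)$. Lemma \ref{LemKato} computes each of its isotypic components, and we get
\begin{equation}\label{EqCuspidal}
\mu\,z_1(v)=\sum n_\xi z_\xi\in\HH^1(H_N)_{(p)} .
\end{equation}

\begin{Prop}\label{PropOrder}
For every level $N$ there is an admissible order $A\subset B_N$ such that $\zeta_1\in\HH^1(A)_{(p)}$. If $\rhobar$ is irreducible, there is also a $c$ such that $\mu\zeta_m\in\HH^1_m(A\otimes\zp[G_m])$ for all $m$.
\end{Prop}

\begin{proof}
Take $M$ as in Proposition \ref{PropSat} and $c\equiv1\pmod M$. Let $A'=B_M\cap\End(H_M)$ and let $A$ be its image in $B_N$.

The intersection pairing twisted by the Atkin--Lehner involution is perfect on $H_M$. For this pairing $\T_M$ is self-adjoint, and the adjoint of $\sigma\in G$ is $\det(\sigma)\sigma^{-1}=\tr(\sigma)-\sigma$. Hence the adjoint of any $x\in B_M$ is $\bar x=\tr(x)-x$. If $x\in A'$, then $\bar x\in A'$, so $\det x=x\bar x$ preserves $H_M$. By Proposition \ref{PropSat}, $A$ is admissible.

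As a left $G$-module, $\End(H_M)$ is a sum of copies of $H_M$. By \eqref{EqCuspidal}, $\zeta_1$ lies in $\HH^1(\End H_M)_{(p)}$. Its image in $\HH^1(\End(H_M)/A')_{(p)}$ vanishes after inverting $p$. This module has no $p$-torsion, because $A'$ is saturated. So $\zeta_1$ comes from $A'$, and hence from $A$.

If $\rhobar$ is irreducible, the $\m$-part of $\zp[\cC_M]$ is zero by \eqref{EqCusps}, so $\pr\cH_M=H_M$. The same argument then applies to $\mu\zeta_m$, with \eqref{EqPr} in place of \eqref{EqCuspidal}.
\end{proof}

\subsection{Tame deformations}
Put $\Omega=\Lambda[[t_1,t_2]]$ and
\[
O_j=\zp[(\Z/p^j)^2]=\zp[[t_1,t_2]]/\big((1+t_1)^{p^j}-1,(1+t_2)^{p^j}-1\big).
\]
Call $\Psi\in\Omega$ \emph{oblique} if the homogeneous part of lowest degree in $t_1,t_2$ of $\Psi\bmod p$ is $u\,(t_1+\lambda t_2)^n$, where $n\geq0$ and where $u\in\FF_p[[t]]$ and $\lambda\in t\FF_p[[t]]$ are non-zero. A \emph{torsion point} is a point $x$ at which $1+t_1$ and $1+t_2$ are roots of unity of $p$-power order.

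\begin{Lem}\label{LemOblique}
Let $\Psi$ be oblique and let $\cL\in\cO\otimes\Omega[1/\Psi]$. Assume that $\cL(x)\in\Lambda\otimes\bar\Q_p$ for every torsion point $x$ with $\Psi(x)\neq0$. Then $\cL\in\cO\otimes\Omega$.
\end{Lem}

\begin{proof}
Write $\cL=\Xi/\Psi'$ in lowest terms and suppose that $\Psi'$ is not a unit. It divides a power of $\Psi$, so the lowest part of its reduction is $u'(t_1+\lambda t_2)^{n'}$. Here $u'\lambda^{n'}$ is neither zero nor a unit.

For $r\geq1$ let $Z_r$ be the locus $1+t_1=(1+t_2)^{p^r}$. Let $x\in Z_r$ be a torsion point of large order. Then $\Psi'(x)/t_2(x)^{n'}$ is integral and reduces to $u'\lambda^{n'}$, so $\Psi'(x)$ has a zero in the open unit disc. In the same way $\Psi(x)\neq0$. By hypothesis, $\Xi(x)$ vanishes at that zero.

The scheme $\{\Xi=\Psi'=0\}\otimes\Q_p$ has dimension at most one, and it has points above infinitely many points of $Z_r$. So one of its irreducible components lies in $Z_r$ without lying above a single point $(t_1,t_2)$. Two distinct $Z_r$ have only finitely many points $(t_1,t_2)$ in common. The scheme therefore has infinitely many components, which is absurd.
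\end{proof}

\begin{Prop}\label{PropTame}
Suppose that $\rhobar$ is irreducible, realized on $\bar V=\FF^2$, and fix $c$. For infinitely many $j$ there are an integer $m_j$, a homomorphism $G_{m_j}\to(\Z/p^j)^2$ and an element $\Psi_j\in\Omega$ such that:
\begin{enumerate}
\item each prime $\ell\mid m_j$ satisfies $\ell\notin\Sigma$, $\ell\nmid c$, $\ell\equiv1\pmod{2p}$ and $\det(1-\rhobar(\Fr_\ell))\neq0$;
\item $\Psi_j$ annihilates $\HH^2_{m_j}(\bar V\otimes O_j)$;
\item the $\Psi_j$ converge to an oblique series.
\end{enumerate}
\end{Prop}

\begin{proof}
Put $\bar\Lambda=\FF[[t]]$, $K=\FF((t))$, $W=\bar V(1)\otimes_\FF\bar\Lambda$ and $W'=\Hom_{\bar\Lambda}(W,\bar\Lambda(1))$. Here $G$ acts on the factor $\bar\Lambda$ of $W$ through $\kappa$, and on $\bar\Lambda(1)$ through $\epsilon$ alone. At a prime as in (1) the local cohomology of $W$ and $W'$ vanishes. Allowing ramification there does not change their global cohomology.

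\emph{Step 1: the real place.} Let $H^i_+(M)$ be the cohomology of the fibre of the map from the Galois cohomology complex over $\Q$ to $\tau_{\geq1}R\Gamma(\R,M)$. For odd $p$ this is ordinary cohomology. It vanishes for $i>2$, and $H^1_+$ consists of the classes trivial at infinity. By Poitou--Tate duality, $H^2_+(M)$ is dual to $H^1_c(M^\vee(1))$, with compact support at the finite places only. In particular $H^2_+$ is right exact.

If $p=2$ and $2M=0$, the module induced from $F$ is an extension of $M$ by $M$. So the square of an annihilator of $H^2_+(M)$ annihilates the $H^2$ of $M$ over $F$. It is thus enough to find annihilators of $H^2_+(W\otimes O_j)$ in $\bar\Lambda[[t_1,t_2]]$ with a limit of the required shape. We then take squares, norms from $\FF$ to $\FF_p$, and lifts to $\Omega$.

Let $n$ be the rank of $H^2_+(W)$. By the Euler characteristic formula, $H^1_+(W)$ has rank $n+2-\dim\bar V(1)^{\iota=1}\geq n$. Choose cocycles $x_1,\dots,x_n$ and $y_1,\dots,y_n$ giving independent classes in $H^1_+(W)$ and $H^1_c(W')$. The character $\kappa$ has infinite order on each decomposition group at a finite place. So $W'$ has no local invariants there, and the $y_i$ remain independent in $H^1(G,W')$.

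\emph{Step 2: the Bockstein matrix.} Let $(x,y)$ be one of the pairs $(x_i,y_{i'})$. The class $x\cup y\in H^2(G,\bar\Lambda(1))$ is locally trivial everywhere. By the Hasse principle for the Brauer group, $x\cup y=d\varphi$ for a cochain $\varphi$. For $v\in\Sigma$ write $y=dy_v$ on $G_{\Q_v}$. Then $\eta_v=\varphi+x\cup y_v$ is a cocycle, with a class in $\Q_v^\times\otimes\bar\Lambda$. After changing $\varphi$ by an element of $\Z[1/\Sigma]^\times\otimes\bar\Lambda$, we may assume that all these classes have valuation zero.

For $\tau\in G$ with $\det(1-\rhobar(\tau))\neq0$ put
\[
\eta(\tau)=\varphi(\tau)+\langle x(\tau),\tau(\tau-1)^{-1}y(\tau)\rangle .
\]
Letting $(x,y)$ vary and trivializing $\mu_p$, we view $\eta$ as a continuous function with values in $M_n(\bar\Lambda)$. At a prime $\ell$ as in (1), the cocycle $\eta_\ell$ defined as above is unramified and takes the value $\eta(\Fr_\ell)$ on Frobenius.

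Let $a:G_m\to\FF_p$ be a character, where the primes dividing $m$ are as in (1). The Bockstein map of $a$ sends $x$ to $\pm a\cup x$. Its Poitou--Tate pairing with $y$ is $\pm\sum_v\mathrm{inv}_v(a\cup\eta_v)$. The terms with $v\in\Sigma$ vanish, since $a$ is unramified there and $\eta_v$ has valuation zero. The real place does not contribute, since $a$ is even. So the matrix of the Bockstein pairing is
\begin{equation}\label{EqBock}
\sum_{\ell\mid m}r_\ell(a)\,\eta(\Fr_\ell).
\end{equation}
By the tame symbol, $r_\ell$ identifies the characters $(\Z/\ell)^\times\to\FF_p$ with $\FF_p$.

\emph{Step 3: commutators.} Let $G'\subset G$ be the kernel of $\epsilon$ and let $\mathcal U=\{\tau\in G':\det(1-\rhobar(\tau))\neq0\}$. This set is not empty. Otherwise the semisimple representation $\rhobar|_{G'}$ would be $1\oplus\det\rhobar$ by the Brauer--Nesbitt theorem. Its invariants would be a non-zero $G$-stable subspace, so $\rhobar$ would be trivial on $G'$ and have abelian image.

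Let $\mathcal B$ be the $\FF_p$-span of $\eta(\mathcal U)$ and let $\mathcal N=G'\cap\ker\rhobar$. The cocycles $x$ and $y$ are homomorphisms on $\mathcal N$. For $\sigma,\sigma'\in\mathcal N$ and $\tau\in\mathcal U$, the relation $d\varphi=x\cup y$ gives
\[
\eta(\tau[\sigma,\sigma'])-\eta(\tau)=\langle x(\sigma'),y(\sigma)\rangle-\langle x(\sigma),y(\sigma')\rangle .
\]
Let $\mathcal B_0\subset\mathcal B$ be the $\FF_p$-span of these matrices.

Choose $\gamma\in G$ acting trivially on $\bar V$ and $\mu_p$, with $u_0=\kappa(\gamma)\neq1$. It acts on $W$ by $u_0$ and on $W'$ by $u_0^{-1}$. Replacing $\sigma$ by $(\gamma\sigma\gamma^{-1})(\gamma^{-1}\sigma\gamma)\sigma^{-2}$ multiplies both $x(\sigma)$ and $y(\sigma)$ by
\[
\lambda=u_0+u_0^{-1}-2\in t\FF_p[[t]]-\{0\}.
\]
Hence $\lambda\mathcal B_0\subset\mathcal B_0$.

The element $\gamma$ is central in $G/\mathcal N$ and acts by scalars different from $1$. So restriction to $\mathcal N$ is injective on $H^1(G,W_K)$ and $H^1(G,W'_K)$. The representations $W_K$ and $W'_K$ are absolutely irreducible and not isomorphic. It follows that the tuples $(x_i(\sigma),y_{i'}(\sigma))$, for $\sigma\in\mathcal N$, span $W_K^n\oplus W_K'^n$. Indeed their span is $G$-stable, and a proper $G$-stable subspace would give a linear relation among the $x_i$ or among the $y_{i'}$.

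By bilinearity, $\mathcal B_0$ spans $M_n(K)$ over $K$. It is a module over the infinite ring $\FF_p[\lambda]$, so it contains a matrix $\mathsf b$ with $\det\mathsf b\neq0$.

\emph{Step 4: the primes.} Write $\mathsf b$ and $\lambda\mathsf b$ as $\FF_p$-linear combinations of finitely many $\eta(\tau)$ with $\tau\in\mathcal U$. By Chebotarev's theorem, choose for each $j$ distinct primes $\ell\equiv1\pmod{2p^j}$, prime to $c$ and $\Sigma$, whose Frobenius elements tend to these $\tau$ as $j$ grows. Let $m_j$ be their product. By \eqref{EqBock} there are two characters $G_{m_j}\to\Z/p^j$ whose Bockstein matrices tend to $\mathsf b$ and $\lambda\mathsf b$.

The complex defining $H^*_+(W\otimes O_j)$ commutes with base change, because $\iota$ acts trivially on $\bar\Lambda\otimes O_j$. It is therefore given by a matrix $\Phi_j$, in degrees $1$ and $2$, lifting a fixed matrix $\Phi$ over $\bar\Lambda$. The coefficients of $t_1$ and $t_2$ in $\Phi_j$ induce the two Bockstein maps. Complete the columns $x_i$ and the rows $y_{i'}$ to matrices $\mathsf X$ and $\mathsf Y$ over $\bar\Lambda$ such that $\mathsf Y$ and $\Phi\mathsf X$ are square and $\mathsf Y\Phi\mathsf X=\mathrm{diag}(0_n,\Phi')$ with $\det\Phi'\neq0$.

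Then $\det(\mathsf Y\Phi_j\mathsf X)$ annihilates the cokernel $H^2_+(W\otimes O_j)$ of $\Phi_j$. Along a subsequence, lifts of these determinants converge to a series whose lowest part is $\pm\det(\Phi')\det(\mathsf b)(t_1+\lambda t_2)^n$.
\end{proof}

\subsection{Integrality in weight two}
\begin{Prop}\label{PropWeightTwo}
For every level $N$, the family $\cL_N=(\cL_f)_{f\in\cF_N}$ satisfies $D\cL_N\in\T_N\otimes\Lambda$.
\end{Prop}

\begin{proof}
By Theorem \ref{TheoKato}, $D\cL_N$ has no pole at a height one prime other than $(p)$. As $\T_N\otimes\Lambda$ is free over $\Lambda$, it suffices to show that $\cL_N\in\T_N\otimes\Lambda_{(p)}$. Take $A$ and $c$ as in Proposition \ref{PropOrder} and put $P_A^\bullet=P^\bullet\otimes_\cR A$.

Suppose that $\rhobar$ is reducible. The composition factors of $A/p$ become trivial over an abelian number field. So $\HH^2(A)_{(p)}=0$ by the Ferrero--Washington theorem \cite{FeW}, and Lemma \ref{LemInt} applies with $\Omega'=\Lambda_{(p)}$.

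Suppose that $\rhobar$ is irreducible, and take the data of Proposition \ref{PropTame}. The perfect complex $\RG_{m_j}(A\otimes O_j)$ reduces to $P_A^\bullet$ modulo $(t_1,t_2)$. So it is represented by the modules $P^i_A\otimes O_j$, with differentials $d^i_j$ lifting $d^i$. Let $z_j$ be a cocycle representing the image of $\mu\zeta_{m_j}$. By Lemma \ref{LemKato}, its reduction modulo $(t_1,t_2)$ represents $E_j\mu\zeta_1$, where the product of Euler factors $E_j$ is a unit of $\T_N\otimes\Lambda$. A fixed power $\Psi_j^r$ annihilates the cokernel of $d^1_j$ modulo $p$. Hence $\Psi_j^r=d^1_js_j+ps'_j$ on $P^2_A\otimes O_j$, for some linear maps $s_j$ and $s'_j$.

Lift all these data to $\Omega$ and pass to a convergent subsequence. We obtain maps $u_\infty=(d^0_\infty,z_\infty)$ and $d^1_\infty$ over $A\otimes\Omega$ with $d^1_\infty u_\infty=0$. The cokernel of $d^1_\infty$ is annihilated by the oblique series $\Psi=\det_\Omega(\Psi_\infty^r-ps'_\infty)$. Let $\cL_\infty$ be the family of coordinates of $(u_\infty,d^1_\infty)$. Lemma \ref{LemInt}, applied at every prime not containing $\Psi$, gives
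\begin{equation}\label{EqAway}
\cL_\infty\in\T_N\otimes\Omega[1/\Psi].
\end{equation}

Fix $f\in\cF_N$ and a torsion point $x$ with $\Psi(x)\neq0$. For large $j$, the point $x$ defines a character $\chi_j$ of $G_{m_j}$. The $j$-th complex specializes at $(f,x)$ to that of $f\otimes\chi_j$. Since $\chi_j$ is unramified at $p$, we have $D_{f\otimes\chi_j}=D_f$. By Lemma \ref{LemKato} and Theorem \ref{TheoKato}, the coordinate $\cL_j(f,x)$ of the specialized complex satisfies $D_f\cL_j(f,x)\in\Lambda_\cO[1/p]$, where $\cO$ does not depend on $j$.

Choose $s$ such that $\det(s,d^1_\infty)$ is non-zero at $(f,x)$. The series $\det(s,d^1_j)(f,x)$ converge to a non-zero limit, so their $\mu$-invariants are eventually bounded. By \eqref{EqCoord}, the $D_f\cL_j(f,x)$ then lie in a fixed compact set $p^{-C}\Lambda_\cO$. Passing to the limit in \eqref{EqCoord} gives $D_f\cL_\infty(f,x)\in\Lambda_\cO[1/p]$.

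Lemma \ref{LemOblique} now shows that $D\cL_\infty$ has no pole along $\Psi$ at any $f$. With \eqref{EqAway} and $p\nmid\Psi$, this gives $D\cL_\infty\in\T_N\otimes\Omega$. Multiply \eqref{EqCoord} by $D$ and set $t_1=t_2=0$. We find $D(E_\infty\mu)^\nu\cL_N\in\T_N\otimes\Lambda$. The elements $D$, $E_\infty$ and $\mu$ are units of $\T_N\otimes\Lambda_{(p)}$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{TheoMain}}
Fix $f\in\cF$ of weight $k>2$ and a level $N$ divisible by its conductor. Let $\pi:\cH_{N,k}\to V(f)$ be the trace to the level of $f$ followed by projection, and let $U$ be the lattice spanned by its image. Put $N_n=Np^n$. Cup product with the $(k-2)$-th power of the universal point of order $p^n$, followed by the trace and by $\pi$, gives a map
\[
\pi_n:\cH_{N_n}\to\cH_{N_n,k}/p^n\to U/p^n .
\]
It commutes with $G$, $T_\ell$ and $S_\ell$. Below, $C$ denotes constants independent of $n$.

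We have $\pi_n(\delta_1)=\pi(\delta_{1,1})\bmod p^n$. The vector $\pi(\delta_{1,1})$ is non-zero, because the corresponding period is a non-zero multiple of $L(f,1)$. This value is non-zero for $k>2$ by the functional equation and \cite{JS}. The action of $G$ on the cusps is abelian, so the elements $(\sigma\tau-\tau\sigma)\sigma'\delta_1$ have no residue. As $V(f)$ is absolutely irreducible, the $\cO$-span of $\pi_n(H_{N_n})$ therefore contains $p^CU/p^n$.

It follows that $\T[G]$ acts on $U/p^{n-C}$ through $A_{N_n}$, compatibly with determinants. In particular $\lambda_f$ factors through $\varprojlim\T_N$. As $f$ is arbitrary, $\T=\varprojlim\T_N$, which recovers a theorem of Shimura and Hida. Proposition \ref{PropWeightTwo} thus defines
\[
\cL'=\varprojlim_N D\cL_N\in\T[[\Gamma]].
\]

\begin{Lem}\label{LemWeight}
We have $\lambda_f(\cL')=D_f\cL_f$.
\end{Lem}

\begin{proof}
Take $c\equiv1\pmod{N_n}$, so that $\mu_j\equiv\mu\pmod{p^n}$. Expand $e_2^{k-2}$ in the basis translated by $\xi$. This gives integers $n_j$ such that, modulo $p^n$,
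\[
\pi_n(\delta_\xi)=\sum_jn_j\pi(\delta_{j,\xi}),\qquad\pi_n(z_\xi)=\sum_jn_j\pi(z_{j,\xi}).
\]
Lemma \ref{LemKato} and \eqref{EqCuspidal} then give
\begin{equation}\label{EqCong}
\pi_n(z_1(v))\equiv z_f(\pi_nv)\pmod{p^{n-C}}\qquad(v\in H_{N_n}).
\end{equation}
Here and below we localize at $(p)$ and clear the fixed denominator of $z_f$.

Choose $\tau_1,\dots,\tau_4\in G$ whose images form a basis of $\End V(f)$. Let $\mathfrak d\in\T$ be the determinant of the matrix $(\tr\tau_i\tau_{i'})$ and let $(\mathfrak d_{ii'})$ be its adjugate. Then $\lambda_f(\mathfrak d)\neq0$. The identity of $2\times2$ matrices
\[
\mathfrak d\,x=\sum_{i,i'}\mathfrak d_{ii'}\tr(x\tau_{i'})\,\tau_i
\]
shows that $\mathfrak dA\subset A_{N_n}$ for every admissible order $A\subset B_{N_n}$. Hence $\mathfrak d\zeta_1$ is represented by a cocycle $z'$ over $A_{N_n}\otimes\Lambda_{(p)}$, and it can be specialized to $U/p^{n-C}$. By \eqref{EqCong}, its specialization is congruent to $\lambda_f(\mathfrak d)z_f$.

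Since $\cR$ spans $\End V(f)$, there is an $s:P^1\to Q$ over $\cR[[\Gamma]]$ with $\lambda_f(\Nm(s,d^1))\neq0$. At level $N_n$, identity \eqref{EqCoord} reads
\[
D\Nm(s\circ(d^0,z'))=\mathfrak d^\nu\cL'\Nm(s,d^1).
\]
Specialize it to $U/p^{n-C}$ by Lemma \ref{LemNrd}, and compare with \eqref{EqCoord} for $f$. We obtain
\[
\lambda_f\big(\mathfrak d^\nu\Nm(s,d^1)\big)\cdot\big(D_f\cL_f-\lambda_f(\cL')\big)\in p^{n-C}\Lambda_{\cO,(p)}.
\]
Let $n$ tend to infinity.
\end{proof}

The $\lambda_f$ of weight greater than $2$ are jointly injective on $\T$. Indeed, a form $g$ of weight $2$ is congruent modulo $p^n$ to its product with the $p^n$-th power of the Eisenstein series $E_{4(p-1)}$. So an element of $\T$ vanishing in all weights greater than $2$ vanishes at $g$ modulo every $p^n$.

Since $D\not\equiv0\pmod\m$, Weierstrass division gives $\cL'=D\cL+\mathcal P$ with $\cL\in\T[[\Gamma]]$ and a polynomial remainder $\mathcal P$. For $f$ of weight greater than $2$, Lemma \ref{LemWeight} and Theorem \ref{TheoKato} show that $D_f$ divides $\lambda_f(\cL')$ in $\Lambda_\cO[1/p]$. So $\lambda_f(\mathcal P)=0$ for all these $f$, and $\mathcal P=0$.

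Thus $\lambda_f(\cL)=\cL_f$ for every $f\in\cF$, and $\z_\T=\cL\,b$ is the required element. It is unique by the definition of $\Delta_\T$. \qed

\subsection{Proof of Theorem \ref{TheoEis}}
Write $\rhobar=\bar\beta\oplus\bar\alpha\bar\epsilon$, where $\alpha$ and $\beta$ are even Dirichlet characters of order prime to $p$. This is possible because $\rhobar$ is odd. Let $\cO$ be unramified over $\zp$ and contain their values, and put $R=\cO/2p$. Consider the two $R$-valued characters
\[
\psi_1[a,b]=\alpha(a)\beta(b),\qquad\psi_2[a,b]=a^{-1}\beta(a)\cdot b\,\alpha(b)
\]
of $\cT_N$, for $N$ divisible enough. By \eqref{EqCusps} they agree on the Hecke operators and lie above $\m$. They restrict to $\beta$ and $\alpha\epsilon$ on $G$.

Let $\Cl_N=\zp[\cC_N]^{\deg=0}/\partial\,\mathrm{Eis}_N$ be the cuspidal class group. It is a $\cT_N$-module, since $\cT_N$ is generated by the Galois and diamond operators.

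\begin{Lem}\label{LemCl}
For some level $N$, the annihilator of $\Cl_N$ in $\zp[\cT_N]$ is killed by $\psi_1$ and $\psi_2$.
\end{Lem}

\begin{proof}
Choose a level $w$ such that the $\psi_i$ factor through $\cT_w$. Take it so divisible by $p$ that they kill the sum of the elements of $\cT_w$. The cusps of width $w$ on $X_1(w^2)$ form a free $\cT_w$-orbit. So the divisors of degree zero supported on them form the augmentation ideal $I$ of $\zp[\cT_w]$.

Put $N=w^2p^r$ and let $\varpi:X_1(N)\to X_1(w^2)$ be the projection. Every cusp above one of width $w$ has width $wp^r$. Thus $p^{-r}\varpi^*y$ is an integral divisor for each $y\in I$.

Let $h$ annihilate $\Cl_N$, and let $E$ be the rational Eisenstein class of level $w^2$ with residue $p^{-r}hy$. Then $\varpi^*E$ is integral. So $E$ defines a character $\Gamma_1(w^2)\to\Q_p/\zp$ which is trivial on $\Gamma_1(N)$. Such a character factors through the closure of $\Gamma_1(w^2)$ in $\mathrm{SL}_2(\zp)$, an open subgroup with finite abelianization. Hence $p^CE$ is integral for a constant $C$ independent of $r$.

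We conclude that $hI\subset p^{r-C}I$. The image of $h$ in $\zp[\cT_w]/p^{r-C}$ is therefore a multiple of the sum of the group elements. For large $r$ this gives $\psi_i(h)=0$.
\end{proof}

Fix such an $N$ and put $\hat H=\pr\cH_N$. The quotient $\hat H/H_N$ is the $\m$-part of $\Cl_N$. Let $\mathcal E$ be the image of $\zp[\cT_N]$ in its endomorphism ring. By the lemma, $\psi_1$ and $\psi_2$ factor through $\mathcal E$.

Let $A$ be the order of Proposition \ref{PropOrder}. Let $A''\subset A$ consist of the elements which preserve $H_N$ and $\hat H$ and act on the quotient through $\mathcal E$. It contains $A_N$ by \eqref{EqCusps}, so it is admissible. For large $r$ it is the kernel of
\[
A\to\Hom(\hat H,p^{-r}H_N/H_N)/\mathcal E .
\]
By \eqref{EqPr} and Lemma \ref{LemRes}, the image of $\zeta_1$ in $\HH^1(\Hom(\hat H,p^{-r}H_N/H_N))_{(p)}$ is the map $v\mapsto\pm\Theta v$, which comes from $\HH^1(\mathcal E)_{(p)}$. By left exactness, $\zeta_1\in\HH^1(A'')_{(p)}$, and its image in $\HH^1(\mathcal E)_{(p)}$ is $\pm\Theta$.

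We claim that $\psi_1\oplus\psi_2:A''\to M_2(\cO/p)$ is compatible with determinants. Put $\phi=\psi_1-\psi_2$ and $\phi'=\tr-\psi_1-\psi_2$, both with values in $R$. Each $\psi_i(x)$ is a root of $Z^2-\tr(x)Z+\det(x)$, so $\phi(x)\phi'(x)=0$ for all $x\in A''$. Polarize this identity at $\iota$, where $\phi(\iota)=2$ and $\phi'(\iota)=0$. We get $2\phi'=0$ in $\cO/2p$, so $\phi'\equiv0\pmod p$. Then $\det=\psi_1\cdot(\tr-\psi_1)\equiv\psi_1\psi_2$, as claimed.

Since $\HH^2(A'')_{(p)}=0$, the formula in the proof of Lemma \ref{LemInt} computes the image of $\cL$ in $\T_N\otimes\Lambda_{(p)}$. By Lemma \ref{LemNrd} we may reduce it along $\psi_1\oplus\psi_2$. Hence $\cL\bmod\m$ is, up to sign, the coordinate in $\Delta(\bar\beta\oplus\bar\alpha\bar\epsilon)$ of the element defined by
\begin{equation}\label{EqEis}
\theta_\alpha\mathbf u_\beta\quad(p\text{ odd}),\qquad\theta_\alpha\mathbf u_\beta\wedge\theta_\beta\mathbf u_\alpha\quad(p=2).
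\end{equation}
Here, for $\eta\in\{\alpha,\beta\}$, we write $\theta_\eta$ and $\mathbf u_\eta\in\HH^1(\cO(\eta))$ for the images of $\theta$ and $\mathbf u$ under $\eta$. Thus $\theta_\eta$ is the Kubota--Leopoldt function interpolating $-\frac12L_\Sigma(\eta\chi,-1)$ for characters $\chi$ of $\Gamma$, and $\mathbf u_\eta$ is the $\Sigma$-imprimitive cyclotomic unit. We use two classical theorems.
\begin{enumerate}
\item By the Ferrero--Washington theorem \cite{FeW}, $\theta_\eta$ is a unit of $\Lambda_{\cO,(p)}$. The element $\mathbf u_\eta$, whose image under Coleman's map is the Kubota--Leopoldt measure, is therefore a basis of $\HH^1(\cO(\eta))_{(p)}$.
\item By the main conjecture for abelian fields (\cite{MW}, and \cite{Gr} for $p=2$), the following holds for Iwasawa cohomology over $\Q_\infty$ after inverting $p$. For $\eta(1)$ we have $\ch(H^1/\mathbf u_\eta)=\ch H^2$. For $\eta(2)$ we have $\theta_\eta\ch H^1=\ch H^2$.
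\end{enumerate}

For odd $p$, these two statements say that $\theta_\alpha\mathbf u_\beta$ is a basis of $\Delta(\cO(\beta)\oplus\cO(\alpha\epsilon))$ at every height one prime. So it is a basis.

For $p=2$, the complex $\RG(\cO(\eta))[1/2]$ is the sum of the complex of $\eta(1)$ over $\Q_\infty$ and a twist, by a character of $\Gamma$, of the complex of $\eta(2)$. So $\theta'_\eta\mathbf u_\eta$ is a basis of $\Delta(\cO(\eta))$, where the twist $\theta'_\eta$ is congruent to $\theta_\eta$ modulo $2$. Moreover $\theta_\alpha\mathbf u_\beta\wedge\theta_\beta\mathbf u_\alpha=\theta_\beta\mathbf u_\beta\wedge\theta_\alpha\mathbf u_\alpha$.

In both cases \eqref{EqEis} reduces to a basis of $\Delta(\bar\beta\oplus\bar\alpha\bar\epsilon)$. Therefore $\cL\bmod\m$ is a unit of $\FF[[t]]$, and $\cL$ is a unit of $\T[[\Gamma]]$. \qed

\subsection{Proof of Corollaries \ref{CorDiv} and \ref{CorProp}}
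For $f\in\cF$, the ideal $I_f$ is generated by $\lambda_f(\cL)\in\Lambda_\cO$. This is the divisibility of Corollary \ref{CorDiv}, and Theorem \ref{TheoEis} gives the equality. The map $\lambda_f:\T[[\Gamma]]\to\Lambda_\cO$ is local, so $\lambda_f(\cL)$ is a unit if and only if $\cL$ is a unit. This is Corollary \ref{CorProp}. \qed

\begin{thebibliography}{CNS}
\small
\bibitem[ARS]{ARS} A. Agashe, K. Ribet, W. Stein, \emph{The modular degree, congruence primes, and multiplicity one}, in Number theory, analysis and geometry, Springer, 2012.
\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem[CGS]{CGS} F. Castella, G. Grossi, C. Skinner, \emph{Mazur's main conjecture at Eisenstein primes}, arXiv:2303.04373.
\bibitem[CLW]{CLW} F. Castella, Z. Liu, X. Wan, \emph{Kato's main conjecture for nonordinary modular forms}, arXiv:2608.29470.
\bibitem[CNS]{CNS} K. \v{C}esnavi\v{c}ius, M. Neururer, A. Saha, \emph{The Manin constant and the modular degree}, J. Eur. Math. Soc. 26 (2024).
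\bibitem[CW]{CW} P. Colmez, S. Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson-Kato}, arXiv:2104.09200.
\bibitem[Co]{Co} B. Conrad, \emph{Arithmetic moduli of generalized elliptic curves}, J. Inst. Math. Jussieu 6 (2007).
\bibitem[FeW]{FeW} B. Ferrero, L. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. 109 (1979).
\bibitem[Fo1]{Fo1} O. Fouquet, \emph{The Equivariant Tamagawa Number Conjecture for modular motives with coefficients in the Hecke algebra}, arXiv:1401.1715.
\bibitem[Fo2]{Fo2} O. Fouquet, \emph{The Equivariant Tamagawa Number Conjectures for modular motives with coefficients in Hecke algebras}, arXiv:2501.07105.
\bibitem[FoW]{FoW} O. Fouquet, X. Wan, \emph{The Iwasawa Main Conjecture for universal families of modular motives}, arXiv:2107.13726.
\bibitem[FK1]{FK1} T. Fukaya, K. Kato, \emph{A formulation of conjectures on $p$-adic zeta functions in noncommutative Iwasawa theory}, Amer. Math. Soc. Transl. Ser. 2, 219 (2006).
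\bibitem[FK2]{FK2} T. Fukaya, K. Kato, \emph{On conjectures of Sharifi}, Kyoto J. Math. 64 (2024).
\bibitem[GV]{GV} R. Greenberg, V. Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. 142 (2000).
\bibitem[Gr]{Gr} C. Greither, \emph{Class groups of abelian fields, and the main conjecture}, Ann. Inst. Fourier 42 (1992).
\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\mathrm{GL}_n$}, Invent. Math. 38 (1976).
\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[KM]{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton, 1985.
\bibitem[MW]{MW} B. Mazur, A. Wiles, \emph{Class fields of abelian extensions of $\Q$}, Invent. Math. 76 (1984).
\bibitem[Na]{Na} K. Nakamura, \emph{Zeta morphisms for rank two universal deformations}, arXiv:2006.13647.
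\bibitem[OA]{OA} OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprint, github.com/openai/math, 2026.
\bibitem[Ro]{Ro} D. Rohrlich, \emph{$L$-functions and division towers}, Math. Ann. 281 (1988).
\bibitem[SU]{SU} C. Skinner, E. Urban, \emph{The Iwasawa main conjectures for $\mathrm{GL}_2$}, Invent. Math. 195 (2014).
\bibitem[Xu]{Xu} R. Xu, \emph{Higher-rank Euler system arguments without big-image hypotheses}, arXiv:2612.43967.
\end{thebibliography}
\end{document}
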